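\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\g}{{\mathbf g}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Compactly supported periodic waves]
{Compactly Supported Periodic Nonlinear Waves for\\
Trapping Perturbations of the Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

We prove in this paper that a smooth, compactly supported perturbation of the
Euclidean metric can confine arbitrarily small nonlinear waves for all time,
even though every linear wave escapes from it. Specifically, we study real
solutions of
\begin{equation}\label{1.1}
\partial_t^2U-\Delta_{\g}U+f(U)=0\,,\qquad (t,x)\in\R\times\R^n\,,\quad n\ge3\,.
\end{equation}
Here $\g$ is a smooth, time-independent Riemannian metric which is Euclidean
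outside a ball. We call $f$ \emph{admissible} if it is odd, real analytic near
$0$, and not linear near $0$. Thus
\begin{equation}\label{1.2}
f(u)=f'(0)\,u+f_1(u)\,,\qquad f_1(u)=\alpha u^p+O(u^{p+2})\,,
\end{equation}
where $\alpha\ne0$ and $p\ge3$ is odd. Examples are $\pm u^p$, $u\pm u^3$, and
$\sin u$. Two known results provide the background.

\medskip\noindent{\bf Linear decay.}
{\it If $f=0$ then, whatever the metric, the energy of a finite energy solution
in any bounded set tends to $0$ as $t\to\pm\infty$.}

\medskip\noindent{\bf Small data scattering.}
{\it If $n=3$, $f(u)=\pm u^5$, and $\g$ is nontrapping, then solutions with small
data in $\dot H^1\times L^2$ are asymptotic to linear solutions as
$t\to\pm\infty$.}

\medskip
For the first see Lax and Phillips \cite{LP}, and Burq \cite{B1} for a
logarithmic rate. The second is a standard consequence of the global Strichartz
estimates of Smith and Sogge \cite{SS}. The first statement needs no hypothesis
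on the geodesics, and it is natural to ask whether the second does. As is noted
in \cite{SS}, the global estimates fail when there is an elliptic closed
geodesic, because linear waves then linger for very long times. They leave in
the end, however, so this does not decide whether small nonlinear waves leave as
well. We show that they need not.

\begin{theorem}\label{theorem1.1}
Let $n\ge3$, and let $\mathcal F$ be a countable family of admissible functions.
There is a smooth metric $\g$ on $\R^n$, Euclidean for $|x|\ge2$, such that for
every $f\in\mathcal F$ the equation \eqref{1.1} has a sequence of real solutions
$U_\nu\in C^\infty(\R^{1+n})$ satisfying
$$
U_\nu(t+2\pi,x)=U_\nu(t,x)\,,\qquad \partial_tU_\nu\not\equiv0\,,\qquad
U_\nu(t,x)=0\ \text{ for }|x|\ge2\,,
$$
and tending to $0$ uniformly with all derivatives. Given $k$ and
$\varepsilon>0$, we may take $\g$ to be within $\varepsilon$ of the Euclidean
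metric in $C^0$, and within $\varepsilon$ of a nontrapping metric in $C^k$.
\end{theorem}

In particular, for the defocusing energy-critical equation in three dimensions,
no smallness condition on smooth, compactly supported data implies scattering for this
metric, or even decay of the local energy. The same holds for every odd power
$p\ge3$, however large, for both signs, and for the Klein--Gordon and
sine--Gordon equations. The assumption that $f$ is not linear is necessary. For
linear $f$, the Fourier coefficients in $t$ of such a solution satisfy elliptic
equations, and so vanish by unique continuation.

The construction is local. By a \emph{flat tube} we mean an open set isometric
to $B\times(\R/T\Z)$, where $B$ is a ball in $\R^{n-1}$ and $T>0$.

\begin{theorem}\label{theorem1.2}
Let $\g_0$ be a metric on a manifold of dimension $n\ge3$ which contains a flat
tube, and let $\mathcal F$ be a countable family of admissible functions. There
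are smooth metrics $\g$, arbitrarily close to $\g_0$ in $C^\infty$ and equal to
$\g_0$ off a compact subset of the tube, with the following property. For every
$f\in\mathcal F$, the equation $\partial_t^2U-\Delta_\g U+f(U)=0$ has a sequence
of smooth, real, nonstationary, $T$-periodic solutions, supported in that
compact set, which tend to $0$ uniformly with all derivatives.
\end{theorem}

This also has a consequence for damped waves. Apply the theorem to a flat
$3$-torus, with $f(u)=u+u^3$, and add to the equation a term $d(x)\partial_tU$,
where $d\ge0$ vanishes exactly on the closure of a thin tube. All solutions of
the linear damped equation tend to $0$; see Lebeau \cite{Le}. The defocusing
nonlinear equation has arbitrarily small nonzero solutions of constant energy.
Joly and Laurent \cite{JL1,JL2} proved decay for analytic subcritical
nonlinearities under the geometric control condition, and under certain weaker
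conditions. The example shows that some geometric condition is needed.

Most of the work that followed \cite{SS} has been in the positive direction.
The global estimates were extended to even dimensions by Burq \cite{B2} and
Metcalfe \cite{M}, and to the unstable trapping between two convex obstacles by
Lafontaine \cite{La}. Large data scattering for the defocusing quintic equation
was proved outside star-shaped obstacles by Blair, Smith and Sogge \cite{BSS}.
Lafontaine and Laurent \cite{LL} proved it outside certain pairs of convex
obstacles, and reduced it in a class of weakly trapping geometries to the absence of nonzero
solutions with precompact orbit. For stable trapping, the slowness of linear
decay has been taken as a sign of nonlinear instability; see Keir \cite{K}.

Localized periodic solutions, or breathers, are expected to be destroyed by the
radiation of their harmonics. See Sigal \cite{Si} and Soffer--Weinstein
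\cite{SW}, and Alexakis--Schlue \cite{AS} for a rigidity theorem near infinity.
The closest existence results known to us are those of Blank,
Chirilus-Bruckner, Lescarret and Schneider \cite{BCLS}, in a one-dimensional
periodic medium whose spectral gaps contain the harmonics, and of Mandel and
Scheider \cite{MS}, whose solutions are only weakly localized. In Theorem
\ref{theorem1.1} with $f'(0)=0$, every harmonic lies in the continuous spectrum,
and yet nothing is radiated. Our metrics are very special. We make no claim
about generic trapping metrics, about obstacles in flat space, or about large
data in the nontrapping case.

The solutions rotate at unit speed around the tube, which reduces \eqref{1.1} to
an equation of mixed type in two variables. Each Fourier mode of the solution
would leak out if left alone. We cancel the leak in the $j$-th mode by means of
two much faster waves, held in two adjacent potential wells, whose nonlinear
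interaction produces the frequency $j$. The fast waves leak in turn, but far
less, and their leaks are cancelled further out. The wells accumulate at the
edge of the support.

Several ideas here are borrowed. Shrinking intervals carrying growing
frequencies appear in the nonuniqueness examples of Pli\'s \cite{P} and
Colombini--Jannelli--Spagnolo \cite{CJS}. Those examples are linear, and have
coefficients that depend on all the variables and are fitted to the solution.
That freedom is absent here, since $\g$ is static and $f$ is given. Cancelling an
error by the interaction of faster oscillations is the principle of convex
integration, as in De Lellis--Sz\'ekelyhidi \cite{DS}. The weighted estimates
follow the method of Agmon \cite{A}.

\section{Rotating Waves}

In this section we deduce Theorems \ref{theorem1.1} and \ref{theorem1.2} from
the following result, which is proved in Sections 3 and 4. We write
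$\T=\R/2\pi\Z$.

\begin{theorem}\label{theorem2.1}
Let $f$ be admissible, with $f_1$ as in \eqref{1.2}, and let $q_0,h_0$ be smooth
positive functions on $[-\delta,\delta]$. For every large integer $N$ there are
an integer $M\ge1$, smooth real functions $c,V$ and $h>0$ on $[-\delta,\delta]$,
and a smooth real function $u\not\equiv0$ on $[-\delta,\delta]\times\T$, odd in
$y$, such that
\begin{equation}\label{2.1}
\partial_x^2u+c\,\partial_y^2u-Vu=q_0\,h\,f_1(u/h)\,,\qquad
\frac{h''}h=\frac{h_0''}{h_0}+V\,.
\end{equation}
The functions $c,V,u$ vanish for $|x|\ge2/N$. As $N\to\infty$, the functions
$M^{-2}c$, $h-h_0$ and $u(x,My)$ tend to $0$ uniformly with all derivatives.
\end{theorem}

\noindent{\it Proof of Theorem \ref{theorem1.2}.}
Use polar coordinates on $B$, with radius $r$, and let $z\in\R/T\Z$. We consider
metrics
$$
\g=dr^2+b(r)^2\,\g_{S^{n-2}}+a(r)^2\,dz^2\,.
$$
Such a metric is determined by the positive functions $a$ and
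$m=(ab^{n-2})^{1/2}$, and $\g_0$ corresponds to $a=1$ and $m=m_0=r^{(n-2)/2}$. On
functions of $(r,z)$,
$$
\Delta_\g=m^{-2}\,\partial_r\,m^2\,\partial_r+a^{-2}\,\partial_z^2\,.
$$
Fix $f$ and an interval of radii. On a small subinterval choose a positive
solution of $\rho''=(m_0''/m_0+f'(0))\rho$, and introduce a variable
$x\in[-\delta,\delta]$ by $dx=\rho^{-2}dr$. For any function $w$,
\begin{equation}\label{2.2}
(\partial_r^2-\rho''/\rho)(\rho w)=\rho^{-3}\,\partial_x^2w\,.
\end{equation}
In particular, $h_0=m_0/\rho$ satisfies $\partial_x^2h_0=-f'(0)\rho^4h_0$. Apply
Theorem \ref{theorem2.1} with this $h_0$ and with $q_0=\rho^4$. Put
$\tau=2\pi M/T$, and
$$
m=\rho h\,,\qquad a^{-2}=1+\tau^{-2}\rho^{-4}c\,,\qquad
U=h(x)^{-1}\,u\bigl(x,\tau(z-t)\bigr)\,.
$$
By \eqref{2.2} and \eqref{2.1}, $m''/m=\rho''/\rho-f'(0)+\rho^{-4}V$. Since
$mU=\rho u$ and $\partial_t^2U=\partial_z^2U$, it follows that
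\begin{align*}
m\bigl(\Delta_\g-\partial_t^2-f'(0)\bigr)U
&=\bigl(\partial_r^2-m''/m-f'(0)+(a^{-2}-1)\tau^2\partial_y^2\bigr)(\rho u)\\
&=\rho^{-3}\bigl(\partial_x^2u-Vu+c\,\partial_y^2u\bigr)=m\,f_1(U)\,.
\end{align*}
Thus $U$ solves the wave equation. It is nonstationary because $u$ is nonzero
and odd in $y$. We multiply $h-h_0$ by a fixed cutoff supported in
$(-\delta,\delta)$ and equal to $1$ for $|x|\le\delta/2$. For large $N$ this does
not change $\g$ near the support of $U$, and it makes $\g$ equal to $\g_0$ outside
the chosen interval. As $N\to\infty$ we have $\g\to\g_0$ and $U\to0$ in
$C^\infty$.

Now list the members of $\mathcal F$ so that each occurs infinitely often, and
choose disjoint intervals inside a fixed compact interval of positive radii. In
the $\nu$-th interval carry out the construction for the $\nu$-th function on
the list. Take $N$ so large that the solution and the change in the metric have
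$C^{k+\nu}$ norms less than $2^{-\nu}\varepsilon$. The changes sum to a smooth
perturbation with the stated properties.\qed

\bigskip

\noindent{\it Proof of Theorem \ref{theorem1.1}.}
Use cylindrical coordinates $(\eta,x',z)\in(0,\infty)\times\R^{n-2}\times\T$ on
$\R^n$. Let $a_1(\eta)$ be smooth and nondecreasing, equal to $1$ near $\eta=1$,
and equal to $\eta$ outside a slightly larger neighborhood of $1$. Let
$0\le\zeta\le1$ be a cutoff supported in $|x'|\le\frac12$ and equal to $1$ near $0$.
For $0\le\kappa\le1$ set
$$
\g_\kappa=d\eta^2+|dx'|^2+a^2dz^2\,,\qquad
a=\eta+(1-\kappa)\,\zeta(x')\bigl(a_1(\eta)-\eta\bigr)\,.
$$
Then $\g_0$ contains a flat tube with $T=2\pi$. It is as close as we like to the
Euclidean metric in $C^0$ if the neighborhoods are small.

For $\kappa>0$ the metric $\g_\kappa$ is nontrapping. Indeed
$\partial_\eta a\ge\kappa$, the quantity $J=a^2\dot z$ is constant along a
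geodesic, and $\ddot\eta=J^2a^{-3}\partial_\eta a$. If $J\ne0$ and the geodesic
stayed bounded, then $\ddot\eta$ would have a positive lower bound, which is
impossible. If $J=0$ the geodesic is a straight line. Since $\g_\kappa\to\g_0$
in $C^\infty$ as $\kappa\to0$, the result follows from Theorem
\ref{theorem1.2}.\qed

\section{Estimates for the Linear Problem}

In this section we define $c$ and $V$, and study the operators
$$
P_l=-\partial_x^2+l^2c+V\,,\qquad l=1,2,\dots,
$$
which govern the modes $\sin ly$. From now on $N$ is large. Constants may depend
on $f,q_0,h_0$, but not on $N$, on $l$, or on the indices and parameters
introduced below. We write $d=p-1$, an even integer.

\medskip\noindent{\bf Cells.}
For $j\ge1$ set
\begin{gather*}
L=\log(j+N)\,,\qquad \ell=e^{-2L}\,,\qquad \Lambda=L^2\,,\qquad
\sigma=\ell/(20\Lambda)\,,\\
K=\lceil e^{L^2}\rceil\,,\qquad k_1=K\,,\qquad k_2=dK+j\,.
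\end{gather*}
We attach the subscript $j$ to $L,\ell,K$ when necessary. For consecutive $j$,
the values of $\ell$ and of $K$ differ by a factor of at most $2$, and those of
$L^{25}$ differ by at most $1$.

Starting at $x=0$, lay down consecutive intervals of lengths
$\ell_1,\ell_1,\ell_2,\ell_2,\dots$. They fill $[0,X)$, where $X\le2/N$. These
intervals and their reflections in the origin are the \emph{cells}, and a cell
of length $\ell_j$ has \emph{level} $j$. Whenever we work in a cell $I$, the
numbers above are those of its level. We use in $I$ the variable
$s\in[0,20\Lambda]$, where $\sigma s$ is the distance from the endpoint nearer
the origin. The two wells of $I$ are centered at $s_1=7\Lambda$ and
$s_2=13\Lambda$, and $D(s)=\min_i|s-s_i|$.

At a junction of two cells, we let $c$ be constant on the adjacent fifth of each.
The constant is $1/K_j$, where $j$ is the level of the cell nearer the origin.
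At the junction $x=0$ it is instead $K_1$. In each cell we set
$$
c=\frac{(s-s_i)^2-1-\varepsilon_i}{(\sigma k_i)^2}
\quad\text{for }|s-s_i|\le2\Lambda\,,\qquad \varepsilon_i=\frac1{4k_i^2-1}\,.
$$
On the three remaining subintervals of the cell, $c$ is a convex combination of
the two neighboring expressions. The coefficients are fixed functions of
$s/\Lambda$, chosen so that $c$ is smooth.

Fix $W\in C_c^\infty(-3,3)$ with $0\le W\le1$ and $W=1$ on $[-2,2]$, and set
$$
V=\sigma^{-2}\sum_{i=1,2}(\varepsilon_i+\mu_i)\,W\bigl((s-s_i)/\Lambda\bigr)\,,
\qquad |\mu_i|\le K^{-6}\,.
$$
Each cell has its own free parameters $\mu_1,\mu_2$, and $\mu$ denotes the
collection of all of them. Note that $V\ge0$. On each cell,
\begin{equation}\label{3.1}
|\partial_x^kc|+|\partial_x^kV|\le C_k\,e^{2kL}K^{-1}\,,
\end{equation}
except that for $|x|\le\ell_1/4$ the bound for $c$ has $K$ in place of $K^{-1}$.
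Hence $c$ and $V$ extend smoothly by $0$ to $|x|\ge X$.

Let $h$ solve the second equation in \eqref{2.1}, with the same Cauchy data at
$0$ as $h_0$, and let $M=K_1$. By \eqref{3.1}, both $M^{-2}c$ and $h-h_0$ tend to
$0$ in $C^\infty$ as $N\to\infty$, uniformly in $\mu$. We put
$q=\alpha q_0h^{1-p}$.

\medskip\noindent{\bf Blocks.}
We say that $l$ is \emph{high} in a cell if $l>K/20$, and \emph{low} otherwise.
The cells in $\pm x\ge0$ in which $l$ is low form an interval $Z_l^\pm$ ending at
$\pm X$, which contains two cells of level $l$. The \emph{blocks} of $l$ are
$Z_l^+$, $Z_l^-$, and the individual cells in which $l$ is high. They partition
$(-X,X)$.

We enlarge a block $Y$ to an interval $\tilde Y$ by adding, at each endpoint
other than $\pm X$, the adjacent tenth of the next cell. The added pieces are
called \emph{collars}. On a collar $c$ is constant and $l^2c\ge K/800$.

Let $B=B_Y$ vanish on $Y$, increase linearly to $L^{25}$ along the nearer half of
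each collar, and remain constant on the farther half. Then $|B'|\le e^{3L}$. Let
$\chi_Y$ be a cutoff which equals $1$ on $Y$ and on the nearer halves, vanishes
near the far end of each collar, and satisfies $|\chi_Y^{(k)}|\le C_k\ell^{-k}$.

\medskip
We shall use Agmon's identity. If $v$ is real and vanishes at the ends of an
interval, and $\Phi$ is Lipschitz, then
\begin{equation}\label{3.2}
\int|(e^\Phi v)'|^2+(Q-\Phi'^2)\,e^{2\Phi}v^2=\int e^{2\Phi}v\,(-v''+Qv)\,.
\end{equation}
The numbers $\varepsilon_i$ are chosen so that each well resonates with exactly
one mode.

\begin{lemma}\label{lemma3.1}
Let $k,l$ be positive integers, and $\varepsilon=1/(4k^2-1)$. Every eigenvalue of
$$
\mathcal M_{l,k}=-\partial_s^2+(l/k)^2(s^2-1-\varepsilon)+\varepsilon
$$
on $L^2(\R)$ has absolute value at least $l/(8k^4)$, with one exception. If $l=k$,
then $0$ is a simple eigenvalue, with eigenfunction $e^{-s^2/2}$.
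\end{lemma}
\noindent{\it Proof.}
The eigenvalues are $E=(2m+1)l/k-(1+\varepsilon)l^2/k^2+\varepsilon$, with $m\ge0$.
Writing $Q=4k^2-1$, we have
$$
kQE=l\,\bigl[(2m+1)Q-4kl\bigr]+k\,.
$$
The bracket is an odd integer. If $l\ge2k$, it follows that $|kQE|\ge l/2$, which
suffices. If $l<2k$ and $E\ne0$, then $|kQE|\ge1$, which again suffices. If
$l<2k$ and $E=0$, then $Q$ divides $k(4l^2-1)$, hence $4l^2-1$, hence $l^2-k^2$.
Since $|l^2-k^2|<Q$, this forces $l=k$, and then $m=0$.\qed

\bigskip

Let $l$ be high in the cell $I$. In the variable $s$, consider the operator
$$
H_l=\sigma^2P_l=-\partial_s^2+Q_l
$$
on $\tilde I$, with Dirichlet conditions. By construction,
$Q_l\ge-2(l/K)^2$ everywhere, and
\begin{equation}\label{3.3}
Q_l\ge\frac{(l\Lambda/K)^2}{2p^2}\quad\text{where }D\ge\Lambda\,.
\end{equation}
Call a Lipschitz function $\Phi\ge0$ on $\tilde I$ \emph{allowed} if $\Phi=0$ where
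$D\le\Lambda$, and $(\partial_s\Phi)^2\le Q_l/2$ elsewhere. Norms and inner
products on $\tilde I$ are taken in the variable $s$.

\begin{lemma}\label{lemma3.2}
If $l\ne k_1,k_2$, then $H_l$ has no spectrum in $[-lK^{-5},lK^{-5}]$. If $l=k_i$, it
has exactly one eigenvalue $\lambda_i$ there. This eigenvalue and its normalized
eigenfunction $\phi_i$, with a suitable sign, satisfy
\begin{equation}\label{3.4}
|\lambda_i-\mu_i|+\bigl\|\phi_i-\pi^{-1/4}e^{-(s-s_i)^2/2}\bigr\|_{L^2}\le K^{-10}\,.
\end{equation}
Let $\Pi$ be the projection onto $\phi_i^\perp$ if $l=k_i$, and the identity
otherwise, and let $H_l^{-1}$ denote the inverse on the range of $\Pi$. For
allowed $\Phi$,
\begin{equation}\label{3.5}
\|e^\Phi\phi_i\|_{H^1}\le C\,,\qquad
\|e^\Phi H_l^{-1}\Pi S\|_{H^1}\le CK^4\,\|e^\Phi S\|_{L^2}\,.
\end{equation}
\end{lemma}
\noindent{\it Proof.}
For $|\lambda|\le lK^{-5}$ and allowed $\Phi$, \eqref{3.2} and \eqref{3.3} give
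\begin{equation}\label{3.6}
\|e^\Phi v\|_{H^1}\le C\,\|e^\Phi(H_l-\lambda)v\|_{L^2}+C\,(l/K)\,\|v\|_{L^2}\,.
\end{equation}
Let $\phi$ be a normalized eigenfunction with such an eigenvalue $\lambda$. Take
$$
\Phi=\frac{l\Lambda}{2pK}\,\min\bigl((D-\Lambda)_+\,,\,\Lambda/2\bigr)\,.
$$
Since $l/K>1/20$ and $\Lambda^2=L^4$, we obtain
$$
\|\phi\|_{H^1(D\ge3\Lambda/2)}\le C\,(l/K)\,e^{-l\Lambda^2/(4pK)}\le K^{-20}\,.
$$
Cutting off, we find functions $\phi^{(i)}$ supported in $|s-s_i|<2\Lambda$ such
that
$$
\|\phi-\phi^{(1)}-\phi^{(2)}\|_{L^2}+
\|(\mathcal M_{l,k_i}+\mu_i-\lambda)\phi^{(i)}\|_{L^2}\le CK^{-20}\,,
$$
where $\mathcal M_{l,k_i}$ is now centered at $s_i$. By Lemma \ref{lemma3.1}, the
nonzero eigenvalues of $\mathcal M_{l,k_i}$ have absolute value at least
$2lK^{-5}$. They are therefore at distance at least $K^{-4}/40$ from
$\lambda-\mu_i$, so $\phi^{(i)}$ is within $CK^{-16}$ of the kernel of
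$\mathcal M_{l,k_i}$. Hence $l=k_i$ for some $i$, and $\pm\phi$ is within
$CK^{-16}$ of the Gaussian in \eqref{3.4}. By orthogonality there is at most one
such eigenvalue. Conversely, if $l=k_i$, a cutoff of the Gaussian is a quasimode
which shows that $H_l$ has an eigenvalue within $K^{-20}$ of $\mu_i$.

The first bound in \eqref{3.5} follows from \eqref{3.6}, as $k_i\le pK$. It implies
that $\|e^\Phi\Pi S\|_{L^2}\le C\|e^\Phi S\|_{L^2}$. The second then follows from
\eqref{3.6} with $\lambda=0$, since $\|H_l^{-1}\Pi\|\le K^5/l$.\qed

\bigskip

We next treat the block $Z=Z_l^+$, in the variable $x$. The statements for
$Z_l^-$ are obtained by reflection.

\begin{lemma}\label{lemma3.3}
For $S\in L^2$ supported in $Z$, the equation $P_lv=S$ has a unique solution on
$\tilde Z$ vanishing at both ends, and
\begin{equation}\label{3.7}
\|e^Bv\|_{L^\infty}+\|(e^Bv)'\|_{L^2}\le C\,\|S\|_{L^1}\,.
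\end{equation}
Let $\psi_l$ solve $P_l\psi_l=0$, with $\psi_l=0$ at the left end of $\tilde Z$ and
$\psi_l(X)=1$. Then $0\le\psi_l\le Ce^{L_l}$, and in each cell of level $l$ in $Z$,
\begin{equation}\label{3.8}
\psi_l\ge e^{-3L}\,,\quad |\partial_s\log\psi_l|\le C/\Lambda\,,\qquad
6\Lambda\le s\le14\Lambda\,.
\end{equation}
If $\int S\psi_l\,dx=0$, then for $x$ in any cell of level greater than $l$,
\begin{equation}\label{3.9}
|v(x)|\le C\int_x^X|S|\,.
\end{equation}
\end{lemma}
\noindent{\it Proof.}
Consider one well in $Z$, translate $s_i$ to $0$, and put $\kappa=l/k_i\le1/20$.
The negative part of $\sigma^2l^2c$ is supported in $[-2,2]$ and is at most
$2\kappa^2$, while $\sigma^2l^2c\ge7\kappa^2$ on $[3,7]$. Also
$$
\int_{-2}^2v^2\,ds\le2\int_3^7v^2\,ds+40\int_{-2}^7(\partial_sv)^2\,ds\,.
$$
Since $80\kappa^2\le\frac12$, and $B'^2\le l^2c$ on the collar, summing over the
wells gives
\begin{equation}\label{3.10}
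\int v'^2+(l^2c+V-B'^2)\,v^2\,dx\ge\tfrac12\int v'^2\,dx\,,\qquad v\in H^1(\tilde Z)\,.
\end{equation}
This yields unique solvability. Together with \eqref{3.2} it yields \eqref{3.7},
because $B=0$ on the support of $S$ and $|\tilde Z|\le1$.

The function $\psi_l$ is the unique minimizer of $\int v'^2+(l^2c+V)v^2$ with its
boundary values, so $\psi_l=|\psi_l|$. Let $x_*$ be the point $s=5\Lambda$ in the
first cell of level $l$. On $[x_*,X]$ we have $|l^2c+V|\le1$, by \eqref{3.1}.
Comparing $\psi_l$ with the function $(x-x_*)_+/(X-x_*)$ and using \eqref{3.10}
gives $\int\psi_l'^2\le Ce^{2L_l}$, and hence the upper bound.

On $[x_*,X]$ we have $|\psi_l''|\le\psi_l$. The maximum principle gives
$$
\psi_l(x)\ge\sinh(x-x_*)/\sinh(X-x_*)\,,
$$
which implies the first bound in \eqref{3.8}. The function $\xi=\psi_l'/\psi_l$
satisfies $|\xi'+\xi^2|\le1$, and it is finite within distance $\ell/40$ of the
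points in \eqref{3.8}. If $|\xi|$ exceeded a large multiple of $1/\ell$ at such a
point, it would blow up within that distance on one side. This proves the second
bound.

Finally, $\int S\psi_l\,dx=-v'(X)$. If this vanishes, then $v$ has zero Cauchy
data at $X$, and \eqref{3.9} follows from Gronwall's inequality.\qed

\bigskip

The last lemma of this section says that the two trapped modes of a cell of level
$j$ do force the mode $j$.

\begin{lemma}\label{lemma3.4}
If $I$ has level $j$, and $\psi_j$ belongs to the block $Z_j^\pm$ containing $I$, then
$$
e^{-CL^4}\le\Bigl|\int_Iq\,\psi_j\,\phi_1^d\,\phi_2\,dx\Bigr|\le e^{CL}\,.
$$
\end{lemma}
\noindent{\it Proof.}
The upper bound follows from Lemmas \ref{lemma3.2} and \ref{lemma3.3}. Put
$\Gamma=\phi_1^d\phi_2$, and let $\varrho$ be $q\psi_j$ divided by its value at
$s_2$. Then $0\le\varrho\le e^{CL}$ on $I$, and $|\partial_s\log\varrho|\le C/\Lambda$
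on $[6\Lambda,14\Lambda]$. We shall define a number $\Gamma_0\ge e^{-C\Lambda^2}$
with the following property. Any sequence of cells and parameters with
$N\to\infty$ has a subsequence along which $\Gamma_0^{-1}\int_I\varrho\,\Gamma\,ds$
has a positive limit. In view of \eqref{3.8}, this proves the lower bound.

We use the Liouville--Green theorem \cite[Chapter 6, Theorem 2.1]{O} in the
following form. Suppose that $Q>0$ on an interval, and
$$
\sup|Q'|\,Q^{-3/2}+\int\bigl(|Q''|\,Q^{-3/2}+Q'^2Q^{-5/2}\bigr)\le\eta\le1\,.
$$
Then $w''=Qw$ has solutions satisfying
$$
w_\pm=Q^{-1/4}e^{\pm\int\sqrt Q}\,(1+O(\eta))\,,\qquad
w_\pm'=\pm Q^{1/4}e^{\pm\int\sqrt Q}\,(1+O(\eta))\,.
$$

Let $Y_1\not\equiv0$ solve $Y''=d^2(s^2-1)Y$ and be bounded at $-\infty$. Let
$Y_2\not\equiv0$ solve $Y''=d^{-2}(s^2-1)Y$ and be bounded at $+\infty$. Since $d$
and $1/d$ are not odd integers, neither function is in $L^2(\R)$, so each grows at
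the other end. Thus, as $s\to+\infty$,
\begin{equation}\label{3.11}
Y_1(s)=O\bigl(s^{-p/2}e^{ds^2/2}\bigr)\,,\qquad
\frac{Y_1'(s)}{Y_1(s)}\sim d\,s\,,\qquad
\frac{Y_2'(-s)}{Y_2(-s)}\sim-\frac sd\,.
\end{equation}
For $w=e^{-ds^2/2}$ we have $(w'Y_1-wY_1')'=(d^2-d)\,wY_1$. By \eqref{3.11}, and
since $p\ge3$, the product $wY_1$ is integrable and the Wronskian vanishes at
$\pm\infty$. Since also $d$ is even,
\begin{equation}\label{3.12}
\int_\R e^{-ds^2/2}\,Y_1=0\,,\qquad\int_\R Y_2^d\,e^{-s^2/2}>0\,.
\end{equation}

Write $\phi_i''=Q^{(i)}\phi_i$, where $Q^{(i)}=Q_{k_i}-\lambda_i$. By \eqref{3.4}
and \eqref{3.5}, $\phi_i(s_i+\cdot\,)$ converges locally uniformly to the
Gaussian. To the left of $s_1-2$ we have $Q^{(2)}>0$, so the Dirichlet condition
makes $|\phi_2|$ increasing there. After normalizing its Cauchy data at $s_1$ and
passing to a subsequence, $\phi_2(s_1+\cdot\,)$ therefore converges in $C^1_{\rm loc}$ to
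a nonzero multiple of $Y_1$. Similarly $|\phi_1|$ decreases to the right of
$s_2+2$, and a normalization of $\phi_1(s_2+\cdot\,)$ converges to $Y_2$.

Let $R$ be a large fixed number. On $J=[s_1+R,s_2-R]$ we have $Q^{(i)}\approx D^2$,
with first and second derivatives $O(D)$ and $O(1)$. The Liouville--Green theorem
applies on $J$ with $\eta=O(R^{-2})$. By \eqref{3.11} and the convergence just
proved, the component $w_+$ dominates in $\phi_2$ at the left end of $J$, and
hence on all of $J$. Likewise $w_-$ dominates in $\phi_1$ at the right end, and
hence on all of $J$. Since $Q^{(2)}=d^2Q^{(1)}+O(K^{-1/2})$ on $J$, the
exponentials in $\Gamma$ cancel up to a bounded factor. Thus
$$
|\Gamma|\approx\Gamma_0\,D^{-p/2}\quad\text{on }J\,,\qquad \Gamma_0=|\Gamma(s_2-R)|\,.
$$
The same formulas give $\Gamma_0\ge e^{-C\Lambda^2}$, because $\phi_1(s_1+R)$ and
$\phi_2(s_2-R)$ are comparable to $1$.

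By the monotonicity noted above, $|\Gamma|\le C\Gamma_0|\phi_1|$ for $s\le s_1-R$,
and $|\Gamma|\le C\Gamma_0|\phi_2|$ for $s\ge s_2+R$. Using \eqref{3.4} and the
bounds on $\varrho$, we conclude that for fixed $R'\ge R$,
$$
\Gamma_0^{-1}\int_{I\cap\{D\ge R'\}}\varrho\,|\Gamma|\,ds\le C\,R'^{-1/2}+o(1)\,.
$$
Along a further subsequence, the translates of $\Gamma_0^{-1}\varrho\,\Gamma$
centered at $s_1$ converge locally uniformly to a multiple of $e^{-ds^2/2}Y_1$.
Those centered at $s_2$ converge to a positive multiple of $Y_2^de^{-s^2/2}$.
Letting $R'\to\infty$ and using \eqref{3.12}, we obtain a positive limit.\qed

\section{Linear estimates yield a nonlinear solution}

In this section we prove Theorem \ref{theorem2.1} by a fixed point argument. At
level $j$ the solution will have amplitude $\beta$, where
$$
\omega=e^{-L^{12}}\,,\qquad\beta=\omega^{1/p}\,.
$$
The losses in Section 3 are thus negligible compared with any fixed power of
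$\beta$.

\medskip\noindent{\bf Norms.}
Near the wells the spectrum of the solution clusters at the multiples of $K$,
while near the ends of a cell it clusters only at $0$. We use a weight that
records this. Let
$$
\Theta(t)=\bigl(\log(t+N)\bigr)^{12}\,,\qquad \theta_j(l)=\Theta\bigl(\max(j,|l|)\bigr)\,.
$$
The function $\Theta$ is increasing and concave for $t\ge0$, we have
$\Theta(j)=L^{12}$, and $0\le\theta_{j+1}-\theta_j\le1$. On a cell $I$ of level $j$,
let $A(x)$ equal $L^{25}$ on the first and last tenths, equal $1$ on the middle
three fifths, and be linear in between. For $l\in\Z$ set
$$
\theta(x,l)=\min_{m\in\Z}\bigl(\theta_j(l-mK)+A(x)|m|\bigr)\,.
$$

\begin{lemma}\label{lemma4.1}
We have $L^{12}\le\theta(x,l)\le\theta_j(l)$, with equality on the right if
$|l|\le K/2$ or if $x$ is in the first or last tenth of $I$. Moreover,
\begin{gather}
|\partial_x\theta(x,l)|\le e^{3L}|l|/K\,,\qquad
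|l|^k\,e^{-\theta(x,l)}\le C_kK^k\omega\,,\label{4.1}\\
\theta(x,l+l')\le\theta(x,l)+\theta(x,l')-L^{12}+12L^{11}\,.\label{4.2}
\end{gather}
\end{lemma}
\noindent{\it Proof.}
If $|m|K\ge2|l|$, then $m$ does no better than $0$ in the minimum. This gives the
equality for $|l|\le K/2$, and the first bound in \eqref{4.1}. The other case of
equality holds because $|\theta_j(l\pm K)-\theta_j(l)|\le\Theta(K)\le L^{25}$.

If the minimizing $m$ satisfies $|l-mK|\le|l|/2$, then $\theta\ge L^{12}+|l|/(2K)$.
Otherwise $\theta\ge\tau^{12}$, where $\tau=\log(\max(j,|l|/2)+N)\ge L$. In that
case $|l|\le2e^\tau$, and $k\tau-\tau^{12}\le kL-L^{12}+C_k$. In either case the
second bound in \eqref{4.1} follows.

By concavity, $\Theta(a+b)-\Theta(a)-\Theta(b)\le\Theta(2j)-2\Theta(j)$ for
$a,b\ge j$. Since $\Theta(2j)-\Theta(j)\le12L^{11}$, this gives \eqref{4.2}.\qed

\bigskip

For $u=\sum_{l\in\Z}\hat u_l(x)e^{ily}$, define
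$$
\|u\|_I=\sum_l\,\sup_I\,e^{\theta(x,l)}|\hat u_l(x)|\,.
$$
Let $\|u\|'_I\le\|u\|_I$ be the same sum, with the supremum replaced by the
quadratic mean over $I$. If $u=\sum_{l\ge1}u_l\sin ly$, we may equally sum over
$l\ge1$ with $u_l$ in place of $\hat u_l$. By \eqref{4.2},
\begin{equation}\label{4.3}
\|uv\|_I\le\omega\,e^{12L^{11}}\,\|u\|_I\,\|v\|_I\,.
\end{equation}

Let $\mathcal K$ be the set of pairs $(\mu,G)$, where
$G=\sum_{l\ge1}G_l(x)\sin ly$ is real, such that in every cell
$$
|\mu_1|\,,\,|\mu_2|\le K^{-6}\,,\qquad\|G\|'_I\le\beta\,.
$$
Give $\mathcal K$ the product topology, with the weak topology of $L^2(I)$ on each
$G_l|_I$. Then $\mathcal K$ is a compact, convex, metrizable subset of a locally
convex space. To each point of $\mathcal K$ we associate a source $S=F+G$ and a
function $u$.

\medskip\noindent{\bf The source.}
On a cell $I$ of level $j$, set
$$
w_I=b_1\phi_1\sin k_1y+b_2\phi_2\sin k_2y\,,\qquad F=q\,w_I^p\,,
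$$
where $b_1=\beta$ and $b_2=t_I\beta$, with $t_I$ to be chosen. The frequencies of
$F$ are $a_1k_1+a_2k_2=(a_1+d\,a_2)K+a_2j$, where $|a_1|+|a_2|\le p$ and $a_1+a_2$ is odd.
These are high in absolute value unless $(a_1,a_2)=\pm(-d,1)$. Hence the only low
mode of $F$ on $I$ is
$$
F_j=(-1)^{d/2}\,2^{-d}p\;\omega\,t_I\,q\,\phi_1^d\phi_2\,.
$$
By Lemma \ref{lemma3.4}, $\int_IF_j\psi_j\,dx=\omega t_I\gamma_I$, where
$\gamma_I$ does not depend on $t_I$, and $e^{-CL^4}\le|\gamma_I|\le e^{CL}$.

Let $Z=Z_j^\pm$, and put $\mathcal R=\omega^{-1}\int_ZG_j\psi_j\,dx$. If a cell in $Z$ has
level $j'$, then $j\le K_{j'}/20$, so $L_j\le2L_{j'}^2$. The weight of the mode
$j$ in that cell is $\theta_{j'}(j)\ge L_j^{12}$. The quadratic mean of $G_j$ over
it is therefore at most
$$
e^{-L_{j'}^{12}/p}\,\omega\le e^{-L_j^6/(64p)}\,\omega\,.
$$
Since $\psi_j\le Ce^{L}$, it follows that $|\mathcal R|\le\frac12e^{-L^5}$. If $I$ and $I'$
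are the first and second cells of level $j$ in $Z$, we take
$$
t_I=\frac{e^{-L^5}}{\gamma_I}\,,\qquad t_{I'}=-\,\frac{e^{-L^5}+\mathcal R}{\gamma_{I'}}\,.
$$
Then $e^{-2L^5}\le|t_I|\le1$ for every cell. The lower bound is the reason for
using two cells at each level. For every $l$ we now have
\begin{equation}\label{4.4}
\int_{Z_l^\pm}S_l\,\psi_l\,dx=0\,.
\end{equation}
This condition says that the mode $l$ does not leak through $\pm X$.

Let $l$ be high in $I$, and extend $\theta(\cdot\,,l)$ to the collars of $I$ by the
constant $\theta_j(l)$. On a collar this differs by at most $1$ from the weight of
the cell that contains the collar. The function
\begin{equation}\label{4.5}
\Phi=\theta(x,l)-\min_x\theta(x,l)+B(x)
\end{equation}
is allowed. Indeed, it vanishes on the middle three fifths of $I$, and elsewhere
$c\ge1/K$ while $|\partial_x\Phi|\le Ce^{3L}l/K$. Since
$\min_x\theta(x,k_i)\le L^{12}+p$, the bounds \eqref{3.5} and \eqref{4.3} give
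\begin{equation}\label{4.6}
\|w_I\|_I\le C\beta/\omega\,,\qquad \|S\|'_I\le e^{CL^{11}}\,.
\end{equation}
Because $|F_j|\le C\omega$, the low modes satisfy the better bound
\begin{equation}\label{4.7}
\sum_{l\le K/20}e^{\theta_j(l)}\,\|S_l\|_{L^1(I,\,dx)}\le C\,|I|\,.
\end{equation}

\medskip\noindent{\bf The function $u$.}
For each $l$ and each block $Y$ of $l$, we define $v_{l,Y}$ on $\tilde Y$. If
$Y=Z_l^\pm$, it is the solution of $P_lv=-1_YS_l$ given by Lemma \ref{lemma3.3}.
If $Y$ is a cell, it is
\begin{equation}\label{4.8}
-\sigma^2H_l^{-1}\Pi(1_YS_l)\,,
\end{equation}
to which we add $b_i\phi_i$ when $l=k_i$. Set
$$
u_l=\sum_Y\chi_Y\,v_{l,Y}\,,\qquad E_l=\sum_Y\,[P_l,\chi_Y]\,v_{l,Y}\,,
$$
and let $u$ and $E$ be the corresponding sine series.

\begin{lemma}\label{lemma4.2}
In every cell, $\|u-w_I\|_I\le e^{CL^{11}}$ and $\|E\|'_I\le e^{-L^{24}}$.
\end{lemma}
\noindent{\it Proof.}
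The commutator $[P_l,\chi_Y]$ has first order and coefficients $O(e^{CL})$, and
it is supported where $B=L^{25}$. We consider three kinds of terms.

First take the terms \eqref{4.8}, where $Y$ is $I$ or an adjacent cell. Apply
\eqref{3.5} with the weight \eqref{4.5}, sum over $l$, and use \eqref{4.6}. The sum
of the $H^1$ norms of these terms, each multiplied by $e^{\theta+B}$, is at most
$e^{CL^{11}}$. They contribute at most $e^{CL^{11}}$ to $\|u-w_I\|_I$, and at most
$e^{CL^{11}-L^{25}}$ to $\|E\|'_I$.

Next take the terms $b_i\phi_i$. Those of $I$ itself make up $w_I$. For those of
an adjacent cell, apply \eqref{3.5} with $\Phi=A-1$, extended by a constant to the
collars. This shows that $\phi_i$ has $H^1$ norm $O(e^{-L^{25}})$ on the collars.
Since $\theta\le\Theta(pK)+1\le CL^{24}$ for these modes, the contribution to either
norm is at most $e^{CL^{24}-L^{25}}$.

Finally take $Y=Z_l^\pm$. Let $j$ be the level of $I$, and let $I'$ run over the
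cells of $Y$, with levels $j'$. On $\tilde Y\cap I$ the weight is $\theta_j(l)$. If
$l\ge j$, then $\theta_j(l)=\Theta(l)\le\theta_{j'}(l)$ for every $j'$, and we use
\eqref{3.7}. This case includes the one where $I$ contains the collar of $Y$,
since then either $l$ is high in $I$ or $j=1$. If $l<j$, then \eqref{4.4} allows us
to use \eqref{3.9}. That bound involves only cells with $j'\ge j$, for which again
$\theta_j(l)\le\theta_{j'}(l)$. In both cases,
$$
e^{\theta_j(l)}\sup_{\tilde Y\cap I}|v_{l,Y}|\le
C\sum_{I'}e^{\theta_{j'}(l)}\,\|S_l\|_{L^1(I',\,dx)}\,.
$$
By \eqref{4.7}, the sum over $l$ is bounded by a constant. By \eqref{3.7}, the
contribution of these terms to $\|E\|'_I$ is at most $e^{CL-L^{25}}$.\qed

\bigskip

\noindent{\it Proof of Theorem \ref{theorem2.1}.}
Define a map $(\mu,G)\mapsto(\mu^*,G^*)$ by
$$
G^*=q_0\,h\,f_1(u/h)-F+E\,,\qquad
\mu_i^*=\mu_i-\lambda_i-\frac{\sigma^2}{b_i}\,\langle1_IS_{k_i},\phi_i\rangle\,.
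$$
We first check that it takes $\mathcal K$ to itself. By \eqref{1.2}, the power series
of $q_0hf_1(u/h)$ consists of $qu^p$ and terms of degree $k\ge p+2$, whose
coefficients are bounded by $C^k$. By \eqref{4.6} and Lemma \ref{lemma4.2},
$\|u\|_I\le C\beta/\omega$. Hence \eqref{4.3} gives
$$
\|u^p-w_I^p\|_I\le\beta^{p-1}e^{CL^{11}}\,,\qquad
\|u^k\|_I\le\omega^{-1}\bigl(\beta e^{CL^{11}}\bigr)^k\,.
$$
Since $p\ge3$ and $\beta^p=\omega$, it follows that
$$
\|G^*\|'_I\le\beta^2e^{CL^{11}}+e^{-L^{24}}\le\beta\,.
$$
By \eqref{3.4}, \eqref{4.6}, and the bound $|b_i|\ge\beta e^{-2L^5}$, we also have
$$
|\mu_i^*|\le K^{-10}+e^{CL^{11}}\omega/\beta\le K^{-6}\,.
$$

The map is continuous. Indeed, along a convergent sequence in $\mathcal K$, the
functions $V$, $h$, $q$ converge uniformly, by \eqref{3.1}. Consequently each
$\psi_l$ converges, as do the simple isolated eigenvalues $\lambda_i$ and their
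eigenfunctions. Each $G_l$ converges weakly in $L^2(-X,X)$, so the numbers $t_I$
converge. Each $v_{l,Y}$ then converges weakly in $H^2$, and hence in $C^1$. By
\eqref{4.1}, $u$ converges uniformly on each $I\times\T$. Thus every coordinate of
$(\mu^*,G^*)$ converges.

By the Schauder--Tychonoff theorem there is a fixed point, which we now consider.
For a cell $I$ and $l=k_i$,
$$
H_lv_{l,I}=-\sigma^21_IS_l+
\bigl(b_i\lambda_i+\sigma^2\langle1_IS_l,\phi_i\rangle\bigr)\,\phi_i\,,
$$
and the last term vanishes because $\mu_i^*=\mu_i$. Thus $P_lv_{l,Y}=-1_YS_l$ for
every $l$ and every block, and so $P_lu_l=-S_l+E_l$. Since $G^*=G$, we have
$S-E=q_0hf_1(u/h)$. Therefore $u$ satisfies \eqref{2.1} on $(-X,X)\times\T$, in the
sense of distributions.

By \eqref{4.1}, every $\partial_y^ku$ is continuous there, and is bounded on each
cell by $C_kK^k\beta$. The equation then bounds $\partial_x^2\partial_y^ku$, and
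interpolation on the cell bounds $\partial_x\partial_y^ku$. Differentiating the
equation and using \eqref{3.1}, we find inductively that $u$ is smooth, and that
on each cell
\begin{equation}\label{4.9}
|\partial_x^m\partial_y^ku|\le C_{m,k}\,K^{C_{m,k}}\,e^{-L^{12}/p}\,.
\end{equation}
Since $\log K\le2L^2$, the right side tends to $0$ as the level tends to infinity.
Hence $u$ extends smoothly by $0$ to $|x|\ge X$, and the extension satisfies
\eqref{2.1}. As $M\le K$ and $L\ge\log N$ in every cell, \eqref{4.9} also shows
that $u(x,My)\to0$ in $C^\infty$ as $N\to\infty$. Finally $u\not\equiv0$, since
$\sup|w_I|\ge\beta/C$, while $|u-w_I|\le e^{CL^{11}}\beta^p$ by Lemma
\ref{lemma4.2}.\qed

\end{document}
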